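# Nonlinear stability of flat spacetime with a dynamical preferred frame

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Maxwell-like model of a dynamical preferred frame, the "aether" develops gradient singularities from arbitrarily small perturbations of flat spacetime. Jacobson and Mattingly asked whether a symmetrized derivative term in the action removes them. We show that for small data it does, if the term is given the right weight. More generally, flat spacetime is globally nonlinearly stable in vacuum Einstein-aether theory whenever the three wave speeds are positive, finite and distinct and the couplings satisfy $c_{123}=c_{14}(1+c_2)$. This three-parameter family includes the sigma model aether, with kinetic term $\nabla_au_b\nabla^au^b$. No symmetry is assumed, the aether may twist, and the data may have $1/r$ tails. The solutions are smooth and causally geodesically complete, and the gradient of the aether decays as $1/t$.

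## I. INTRODUCTION

A preferred frame is compatible with general covariance only if it is dynamical, and a dynamical frame can be destroyed by its own evolution. If its flow lines cross, there is no longer a preferred frame at the crossing point. The least one can ask of such a theory is that this does not happen when the vacuum is slightly disturbed.

The model studied by Jacobson and Mattingly [1] fails this test. Its Lagrangian contains only the antisymmetrized derivative of the unit vector $u^a$, and among its solutions is flat spacetime with $u^a$ normal to a family of parallel spacelike surfaces. The slightest bump in the initial surface produces a caustic. Those authors left open whether a term $\nabla_{(a}u_{b)}\nabla^{(a}u^{b)}$ would eliminate such singularities. Clayton [2] found further singular solutions of the model. Contaldi, Wiseman and Withers [3] characterized the caustics, gave numerical evidence that a divergence term suppresses them, and noted that it was not known which couplings give a well behaved aether.

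Much has since been learned about the general two-derivative theory. Its linearized modes were found in Ref. [4], spherical collapse was simulated in Ref. [5], and positivity of energy was established for a class of data in Ref. [6]. Sarbach, Barausse and Preciado-López [7] showed that the initial value problem is well posed locally in time for a range of couplings. These results do not exclude singularities at late times, and we know of no earlier global existence theorem near flat spacetime with propagating aether modes. In this paper we prove one.

The corresponding theorem in general relativity [8,9] relies on there being a single light cone. Here there are three. Systems with several speeds have been treated when their coefficients depend on derivatives of the unknown, as in elasticity [10,11]. Our coefficients depend on the fields themselves, whose $1/r$ tails displace each cone logarithmically.

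Several of our tools come from earlier work. The gauge is that of Kovács and Reall [12], adapted to the aether. The use of scaling in place of boosts is due to Klainerman and Sideris [10] (see also Ref. [13]). Integration along displaced characteristics, and the ordering of energies by the number of weighted vector fields, follow Alinhac and Lindblad [14]. To these we add a bound on the displacement that loses only logarithms, and a time-averaged estimate that controls the undifferentiated fields at top order.

Section II defines the theory and states the result. Section III shows that the gauge-fixed equations are hyperbolic, and section IV identifies the couplings for which no wave acts on itself at quadratic order. Sections V and VI contain the decay and energy estimates. Section VII discusses the scope of the result.

## II. AETHER DYNAMICS

### A. Action

With signature $({+}{-}{-}{-})$ and $u^au_a=1$, the Lagrangian is proportional to

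$$
L=-R-c_1\nabla_au_b\nabla^au^b-c_2(\nabla_au^a)^2-c_3\nabla_au_b\nabla^bu^a-c_4\dot u^a\dot u_a, \tag{2.1}
$$

where $\dot u^a=u^b\nabla_bu^a$. We write $c_{13}=c_1+c_3$, etc. About flat spacetime there are two modes of helicity $\pm2$, two of helicity $\pm1$, and one of helicity 0, with squared speeds [4]

$$
s_2^2=\frac1{1-c_{13}},\quad
s_1^2=\frac{2c_1-c_1^2+c_3^2}{2c_{14}(1-c_{13})},\quad
s_0^2=\frac{c_{123}(2-c_{14})}{c_{14}(1-c_{13})(2+c_{13}+3c_2)}. \tag{2.2}
$$

We assume that the denominators are nonzero, that these three numbers are positive and distinct, and that

$$
c_{123}=c_{14}(1+c_2). \tag{2.3}
$$

Then $s_0^2/s_2^2=(2-c_{14})/(2+c_{14})$.

For the extension proposed in Ref. [1] one has $c_2=c_4=0$, and (2.3) reduces to $c_3=0$. The symmetrized and antisymmetrized terms then combine into $\nabla_au_b\nabla^au^b$. The squared speeds are in the ratio $1:(2-c_1)/2:(2-c_1)/(2+c_1)$, so all our assumptions hold for $0<c_1<1$. This sigma model was singled out in Ref. [15] for a different reason, the positivity of its Hamiltonian in a fixed flat metric.

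### B. Field equations

Let $\Phi\in\mathbb R^{13}$ consist of the deviation of $g_{\alpha\beta}$ from the Minkowski metric and the three components $u^i$. Up to a divergence, $\sqrt{-g}L=\frac12\partial_\alpha\Phi\cdot E^{\alpha\beta}(\Phi)\partial_\beta\Phi$. The field equations are $\mathcal E=0$, where $\mathcal E$ equals $E^{\alpha\beta}\partial_\alpha\partial_\beta\Phi$ plus terms quadratic in $\partial\Phi$. For a covector $k$, the matrix $E(k)=E^{\alpha\beta}k_\alpha k_\beta$ is symmetric.

A diffeomorphism acts by $\delta\Phi=K^\alpha(\Phi)\partial_\alpha\xi+\xi^\alpha\partial_\alpha\Phi$, where $K(k)=K^\alpha k_\alpha$ is injective for $k\ne0$. General covariance implies

$$
\partial_\alpha(K^{\alpha T}\mathcal E)_\beta=\mathcal E\cdot\partial_\beta\Phi,\qquad E(k)K(k)=0. \tag{2.4}
$$

The four equations $K(dt)^T\mathcal E=0$ thus contain no second time derivatives. They are the initial value constraints [16].

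Waves of speed $s$ relative to the aether propagate on the cone of

$$
g_s^{ab}=g^{ab}+(s^{-2}-1)u^au^b .
$$

The four functions $-g_s^{ab}\nabla_a\nabla_bx^\beta$ have the form $H_s^\alpha(\Phi)\partial_\alpha\Phi$, and the gauge variation of the connection gives

$$
H_s(k)K(k)=g_s(k,k)\,\mathbb 1. \tag{2.5}
$$

Choose two large auxiliary speeds $s_4>s_3>\max(s_0,s_1,s_2)$, and set $H=H_{s_3}$ and $\hat H=H_{s_4}$. Our gauge condition is $\mathcal H:=H^\alpha\partial_\alpha\Phi=0$, and we solve the reduced equation

$$
\mathcal E+\hat H^{\alpha T}\partial_\alpha\mathcal H=0. \tag{2.6}
$$

Any solution of the constraints can be made to satisfy $\mathcal H=0$ initially by adding a term $K(dt)\xi$ to $\partial_t\Phi$. This is a change of coordinates, and it alters the size of small data by a bounded factor. The constraints and (2.6) then give $\partial_t\mathcal H=0$ initially. By (2.4) and (2.5), $\mathcal H$ obeys a homogeneous linear wave equation with metric $g_{s_4}$, so it vanishes everywhere and $\mathcal E=0$.

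### C. Stability theorem

We consider smooth data on $\mathbb R^3$ for which

$$
\sup_x\left(\langle r\rangle^{1+m}|\nabla^m\Phi|+\langle r\rangle^{2+m}|\nabla^m\partial_t\Phi|\right) \tag{2.7}
$$

is finite for every $m$. Here $\langle r\rangle=(1+r^2)^{1/2}$, and $\nabla$ without an index is the flat spatial gradient.

**Theorem.** *Let the couplings be as in section II A, and let $\theta>0$. There are constants $\epsilon_1,C>0$ with the following property. If the data satisfy the constraints, and (2.7) is at most $\epsilon_0\le\epsilon_1$ for all $m\le41$, then they have a smooth development on all of $\mathbb R^4$, with*

$$
|\partial\Phi|+|\partial^2\Phi|\le\frac{C\epsilon_0}{1+|t|},\qquad
|\Phi|\le\frac{C\epsilon_0}{(1+|t|+r)^{1-\theta}} .
$$

*The metric is causally geodesically complete. The flow lines of the aether are complete and do not cross.*

Such data are plentiful. Take any small, smooth, compactly supported $(\Phi,\partial_t\Phi)$. Add $\psi\delta_{ij}$ to $g_{ij}$, and add the tracefree part of $\partial_{(i}V_{j)}$ to $\partial_tg_{ij}$. On these corrections the linearized constraints are nonzero multiples of $\Delta\psi$ and $(1-c_{13})(\Delta V+\frac13\nabla\,\mathrm{div}\,V)$. Both operators have inverses taking $O(r^{-4})$ to $O(r^{-1})$ in weighted Hölder spaces, and the nonlinear terms are $O(r^{-4})$. A contraction argument solves the constraints, and elliptic regularity gives (2.7).

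## III. LINEARIZED THEORY

Any constant $\Phi$ is a flat solution in skew coordinates, so the mode analysis of Ref. [4] applies to $E(k)$ at every small $\Phi$. It shows that $\ker E(k)/\mathrm{im}\,K(k)$ has dimension 2, 2 and 1 on the cones of speed $s_2$, $s_1$ and $s_0$.

This quotient is trivial when $k_a=u_a$. Indeed, for a homogeneous perturbation in synchronous gauge the quadratic Lagrangian is

$$
\tfrac14(1-c_{13})\,\partial_tg_{ij}\partial_tg_{ij}-\tfrac14(1+c_2)(\partial_tg_{ii})^2+c_{14}\,\partial_tu^i\partial_tu^i ,
$$

which is nondegenerate by our assumptions. By continuity the quotient is also trivial for $k=dt$, and on the $s_4$ cone if $s_4$ is large enough.

The principal symbol of (2.6) is $M(k)=E(k)+\hat H(k)^TH(k)$, and

$$
K(k)^TM(k)=g_{s_4}(k,k)H(k). \tag{3.1}
$$

Off the $s_4$ cone, therefore, $Me=0$ is equivalent to $Ee=He=0$. Using (2.5) we see that $M(dt)$ is invertible, and that $\ker M$ has dimension 2, 2 and 1 on the physical cones. On the $s_3$ cone the kernel contains the four-dimensional space $\mathrm{im}\,K$. On the $s_4$ cone it has dimension at least four, by (3.1). These dimensions add up to 13, so they account for all 26 roots of $\det M$ in the frequency.

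On the $s_4$ cone, $Me=He=0$ implies $Ee=0$. Then $e$ is pure gauge, and (2.5) gives $e=0$. Thus every wave of speed $s_4$ violates the gauge condition. We call the other four speeds *active*.

In terms of $U=(\partial_t\Phi,\nabla\Phi)$, Eq. (2.6) becomes

$$
\partial_tU+A^i(\Phi)\partial_iU=Q(\Phi;U,U), \tag{3.2}
$$

with $Q$ a symmetric bilinear form in its last two arguments. For a unit vector $\nu$ and $k=(-s,\nu)$,

$$
(A^i\nu_i-s)(k\otimes e)=\big(M(dt)^{-1}M(k)e,\,0\big). \tag{3.3}
$$

The vectors $k\otimes e$ with $e\in\ker M(k)$ therefore give 26 independent eigenvectors with nonzero eigenvalues. The rank of $A^i\nu_i$ is at most 26, so its kernel supplies the other 26. The system (3.2) is hence diagonalizable, with real eigenvalues of constant multiplicity.

From now on $A^i$ without an argument means $A^i(0)$, and $A(\xi)=A^i\xi_i$. The eigenvalues of $A(\xi)$ are $s|\xi|$, with $s\in\{0,\pm s_0,\dots,\pm s_4\}$. The eigenprojections $P_s(\xi)$ are smooth, homogeneous of degree zero, and rotationally covariant, and $P_s(-\xi)=P_{-s}(\xi)$.

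Applying the gradient and the Laplacian in $\xi$ to $(A(\xi)-s|\xi|)P_s=0$ gives $P_sA^iP_s=s\,\xi_iP_s/|\xi|$ and $P_sA^i\partial_{\xi_i}P_s=sP_s/|\xi|$. With $x=r\omega$ and $P_s=P_s(\omega)$, it follows that for any field $V$,

$$
rP_sA^i\partial_i(P_sV)=s\,\partial_r(rP_sV). \tag{3.4}
$$

Let $B^i(e)$ be the derivative of $A^i(\Phi)$ at $\Phi=0$ in the direction $e$, and let $\ell_s(\nu;e)$ be the corresponding derivative of the eigenvalue $s$. Since the multiplicities are constant,

$$
P_s(\nu)\,B^i(e)\nu_i\,P_s(\nu)=\ell_s(\nu;e)P_s(\nu). \tag{3.5}
$$

## IV. SELF-INTERACTION OF THE WAVES

In this section we show that for each active speed $s$, and each $v=k\otimes e$ in the range of $P_s(\nu)$,

$$
\ell_s(\nu;e)=0,\qquad P_s(\nu)Q(0;v,v)=0. \tag{4.1}
$$

This is a null condition of the kind used in Ref. [11]. Its first part says that a wave does not change its own speed.

Insert $\Phi=f(k\cdot x)e$ in (3.2), keep the quadratic terms, and apply $P_s$. The result is

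$$
\ell_s(\nu;e)\,v\,ff''-P_sQ(0;v,v)\,f'^2. \tag{4.2}
$$

By (3.3), this vanishes if the quadratic part $y$ of (2.6) lies in $\mathrm{im}\,M(k)$.

### Helicity one and two

Some rotation about $\nu$ acts as $-1$ on the range of $P_s$. It reverses $\ell_s(\nu;e)$, which is invariant. It preserves $P_sQ(0;v,v)$, which lies in that range. Both therefore vanish.

### Gauge waves

Let $X^\alpha$ be inertial coordinates for the flat solution, and let $k$ lie on the $s_3$ cone. The coordinates $x=X+\epsilon\,\xi F(k\cdot X)$ satisfy the gauge condition exactly. Since $k\cdot X$ is a function of $k\cdot x$, they give an exact solution depending only on $k\cdot x$, whose first order part is $-\epsilon K(k)\xi F'$. At second order the equation says that $y\in\mathrm{im}\,M(k)$. As $F$ is arbitrary, (4.1) follows.

### Helicity zero

The cokernel of $M(k)$ is spanned by $e^*=e+K(k)\xi$, with $\xi$ chosen so that $\hat H(k)e^*=0$. The linear parts of $\mathcal E$ and $\mathcal H$ vanish on our wave. Hence $e^*$ annihilates the quadratic part of the gauge term in (2.6), and by (2.4) $K(k)\xi$ annihilates the quadratic part $\mathcal E^{(2)}$ of $\mathcal E$. Thus $e^*\cdot y=e\cdot\mathcal E^{(2)}$.

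The latter is obtained by varying $f$ in the cubic Lagrangian, which is a constant times $ff'^2$. It is therefore proportional to $ff''+\frac12f'^2$. Comparing with (4.2) gives

$$
P_sQ(0;v,v)=-\tfrac12\,\ell_s(\nu;e)\,v, \tag{4.3}
$$

so only $\ell_s$ needs to be computed. It is gauge invariant, since a gauge wave changes $g_s(k,k)$ by a multiple of $g_s(k,k)=0$.

For a wave along $z$ we may take

$$
ds^2=(1+2n)dt^2-(1+2l)dz^2-(1+2\phi)(dx^2+dy^2),
$$

with the aether normal to the surfaces of constant $t$. The quadratic Lagrangian is

$$
(1-c_{13})(l_t^2+2\phi_t^2)-(1+c_2)(l_t+2\phi_t)^2+2\phi_z^2+4n_z\phi_z+c_{14}n_z^2 .
$$

Varying $n$ and $l$ gives $n=-2\phi/c_{14}$ and $l=-2(1+c_2)\phi/c_{123}$, in agreement with Table I of Ref. [4]. The coordinate speed is $s_0(1+n-l)$, so

$$
\ell_{s_0}=2s_0\left(\frac{1+c_2}{c_{123}}-\frac1{c_{14}}\right)\phi . \tag{4.4}
$$

This vanishes precisely when (2.3) holds, which completes the proof of (4.1).

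## V. DECAY ESTIMATES

### A. Continuity argument

We place the data at $t=1$, evolve to the future, and write $\tau=t+r$. Equation (2.6) is invariant under the translations $\partial_\alpha$, the rotations $\Omega$ (acting as Lie derivatives), and the scaling $S=t\partial_t+r\partial_r$. We call $\Omega$ and $S$ *weighted*.

Let $Z^I$ be a word in these vector fields, with the translations to the left. Its *order* $|I|$ is its length, and its *weight* $j(I)$ is the number of weighted letters. Set $\Phi_I=Z^I\Phi$ and $U_I=\partial\Phi_I$. Differentiating (3.2) along its symmetries gives

$$
\partial_tU_I+A^i(\Phi)\partial_iU_I=N_I:=\sum Q(0;U_J,U_L)-\sum_{|J|\ge1}B^i(\Phi_J)\partial_iU_L+\text{cubic terms}. \tag{5.1}
$$

The sums run over splittings of $I$ into two subwords. The cubic terms have the same form, with at least one further factor $\Phi_{J'}$ and coefficients smooth in $\Phi$. In each term the letters of $I$ are shared among the factors.

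We also use the constant coefficient form

$$
\partial_tU_I+A^i\partial_iU_I=F_I=\partial_iG_I^i+Y_I. \tag{5.2}
$$

Here $G^i_I$ and $Y_I$ are obtained in the same way from $G^i=-(A^i(\Phi)-A^i)U$ and from $Y=Q+(\partial_iA^i(\Phi))U$. Note that $Y$ is quadratic in $U$.

Let $\|\cdot\|$ be the norm of $L^2(\mathbb R^3)$, and define

$$
\|f\|_X=\big\|\sup_r r|f|\big\|_{L^2(S^2)},\quad
\|f\|_{X'}=\Big\|\int r|f|\,dr\Big\|_{L^2(S^2)},\quad
\|f\|_{\rm ray}=\sup_\omega\Big(\int|f|^2dr\Big)^{1/2}.
$$

Then $\|fg\|\le\|f\|_X\|g\|_{\rm ray}$ and $\|fg\|_{X'}\le\|f\|\,\|g\|_{\rm ray}$. Let $\Pi_\lambda$ be a smooth radial cutoff to frequencies of dyadic size $\lambda$; we use the same symbol for slightly wider cutoffs. Radial integration gives $\|f\|_X^2\le2\|f\|\,\|\nabla f\|$. From this and its dual,

$$
\|\Pi_\lambda f\|_X\lesssim\lambda^{1/2}\|f\|,\qquad
\|\Pi_\lambda f\|\lesssim\lambda^{1/2}\|f\|_{X'} . \tag{5.3}
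$$

Systems of constant multiplicity have local smooth solutions, which continue as long as $\Phi$ remains small and $U$ remains bounded in $H^m$ for some $m>5/2$ [17]. Here this is applied to $(\Phi-\Phi|_{t=1},U)$. On bounded time intervals, weighted energy estimates keep $\langle r\rangle^{m+\sigma}\nabla^mU$ in $L^2$ for all $\sigma<1/2$. The norms below are therefore finite and continuous in time.

Fix a small $\delta>0$ and put $\delta_j=(j+1)\delta$ and $\eta=10\delta_{40}$. Let $\epsilon=\Lambda\epsilon_0$, with $\Lambda$ large. Suppose that on $[1,T_*]$

$$
\|U_I\|\le\epsilon\,t^{\delta_{j(I)}},\qquad |I|\le40, \tag{5.4}
$$

$$
\|\tau^{-\eta}\Phi_I\|_X\le\epsilon\quad(|I|\le40),\qquad
|\Phi_I|\le\epsilon\,\tau^{-1+\eta}\quad(|I|\le36). \tag{5.5}
$$

We shall recover these bounds with $\epsilon$ replaced by $C\epsilon_*$, where

$$
\epsilon_*^2=\epsilon(\epsilon_0+\epsilon^2)=\epsilon^2(\Lambda^{-1}+\epsilon).
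$$

Implied constants may depend on the speeds, the couplings and $\delta$, but not on $\Lambda$, $\epsilon_0$ or $T_*$. A superscript $+$ in an exponent stands for $C\eta$, with $C$ independent of $\delta$. We take $\delta$ so small that these losses are smaller than each of the fixed positive exponents with which they are compared. Statements about neighborhoods of the cones refer to $t\ge t_0$, with $t_0$ large enough to separate the cones. For $t\le t_0$, (5.4) and (5.5) suffice.

### B. Decay away from the cones

Let $d=1+\min_{0\le i\le4}|r-s_it|$. We first show that

$$
|U_I|\lesssim\epsilon\,\tau^{-1+}d^{-3/4},\qquad|I|\le33. \tag{5.6}
$$

Suppose that $|U_I|\lesssim\epsilon\tau^{-1+}d^{-\sigma}$ for $|I|\le m$. By (5.5) this holds with $\sigma=0$ and $m=35$. For $|I|\le m-1$ we then have $|F_I|\lesssim\epsilon^2\tau^{-2+}d^{-\sigma}$, and (5.2) gives

$$
(tA^i-x^i)\partial_iU_I=tF_I-SU_I=O(\epsilon\tau^{-1+}d^{-\sigma}). \tag{5.7}
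$$

We claim that $\sigma$ can be replaced by $(1+\sigma)/2$ for these $I$. We may assume that $d$ is large. Let $\rho$ be a small multiple of $d^{(1+\sigma)/2}$. Call the region $r\le\frac12t\min s_i$ the *interior*.

Outside the interior, angular derivatives are bounded by $r^{-1}$ times rotations, so

$$
(tA(\omega)-r)\partial_rU_I=O(\epsilon\tau^{-1+}d^{-\sigma}). \tag{5.8}
$$

The eigenvalues of the matrix on the left have size $\gtrsim d$. Using (5.2) for the time derivative, we get $|\partial U_I|\lesssim\epsilon\tau^{-1+}d^{-1-\sigma}$. Taylor's formula on $[t-\rho,t]$ gives

$$
|\partial_t\Phi_I|\lesssim\rho^{-1}\sup|\Phi_I|+\rho\sup|\partial_t^2\Phi_I|\lesssim\epsilon\tau^{-1+}d^{-(1+\sigma)/2}.
$$

If this interval reaches $t=1$, we integrate from the data instead. The spatial derivatives follow from $r\partial_r=S-t\partial_t$ and the rotations.

In the interior, use $\partial_t=(S-x\cdot\nabla)/t$ in the second order equation for $\Phi_I$. This gives a spatial system with source $O(\epsilon t^{-2-\sigma+})$ and symbol $M(-x\cdot\xi/t,\xi)$. The system is uniformly elliptic, since $r/t$ is below every wave speed. The interior gradient estimate on a ball of radius $\rho$ gives

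$$
|\nabla\Phi_I|\lesssim\epsilon\rho^{-1}t^{-1+}+\epsilon\rho\,t^{-2-\sigma+},
$$

and $\partial_t\Phi_I$ is recovered from $S$. This proves the claim, and two applications give (5.6).

Near a cone, only the outgoing wave of that speed is large. Let $s$ be one of the five speeds, $q=r-st$, and $k=(-s,\omega)$. For $|q|\le t^{1/2}$ and $|I|\le33$,

$$
U_I=k\otimes\partial_r\Phi_I+O(\epsilon t^{-3/2+}),\qquad
|(1-P_s(\omega))U_I|\lesssim\epsilon t^{-3/2+}. \tag{5.9}
$$

The first relation follows from (5.5) by expressing $\partial_t$ and the angular derivatives through $S$ and $\Omega$. For the second, (5.8) gives $\partial_r(1-P_s)U_I=O(\epsilon t^{-2+})$. By the first relation, the average of $U_I$ over a radial segment of length $t^{1/2}$ is $O(\epsilon t^{-3/2+})$. Together these give the result.

For $s=s_4$, differentiating $\mathcal H=0$ gives $H^\alpha(0)\partial_\alpha\Phi_I=O(\epsilon^2t^{-2+})$. This linear map is injective on the range of $P_{s_4}$, so $U_I$ itself is $O(\epsilon t^{-3/2+})$ there. For an active speed, (4.1) and (5.9) give

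$$
|\ell_s(\omega;\partial_r\Phi_I)|\lesssim\epsilon t^{-3/2+}. \tag{5.10}
$$

The *strip* of an active speed is the region $|q|\le t^{1/8}$. Outside the four strips we have, for $|I|\le33$,

$$
\|U_I\|+t\|U_I\|_\infty+t\|\tau^\eta U_I\|_{\rm ray}\lesssim\epsilon\,t^{-1/32+}. \tag{5.11}
$$

### C. The undifferentiated fields

The following estimate will be used twice. Let $n$ be 28 or 40, and let $0<\mu\le\beta\le\eta$. Suppose that $\|U_I\|\lesssim\epsilon t^\mu$ for $|I|\le n$, and that

$$
\|\tau^{-\beta}\Phi_I\|_X\lesssim\epsilon\quad(|I|\le n),\qquad
|\Phi_I|\lesssim\epsilon\tau^{-1+\beta}\quad(|I|\le n-4). \tag{5.12}
$$

*Then (5.12) holds with $\beta$ replaced by $\beta/2+3\mu$ and $\epsilon$ replaced by $\epsilon_*$.*

To see this, note that for $|J|\le n/2+1$,

$$
\|U_J\|_{\rm ray}+t^{-\beta}\|\tau^\beta U_J\|_{\rm ray}\lesssim\epsilon t^{-1+\mu}.
$$

This follows from (5.6) in the interior, and from the Sobolev inequality on spheres elsewhere. In each product we put the factor of highest order in $L^2$ if it is a $U$, and in $X$ if it is a $\Phi$. This gives

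$$
\|G_I\|\lesssim\epsilon^2t^{-1+\mu+\beta},\qquad
\|Y_I\|_{X'}\lesssim\epsilon^2t^{-1+2\mu},\qquad|I|\le n, \tag{5.13}
$$

and also $\|F_I\|\lesssim\epsilon^2t^{-1+\mu+\beta}$ for $|I|\le n-1$.

Initially $|U_I|\lesssim\epsilon_0\langle r\rangle^{-2}$, so $\|\Pi_\lambda U_I\|\lesssim\epsilon_0\lambda^{1/2}$ at $t=1$. The constant coefficient evolution is bounded on $L^2$. Duhamel's formula, (5.3) and (5.13) therefore give

$$
\|\Pi_\lambda U_I\|+t\|\Pi_\lambda F_I\|\lesssim(\epsilon_0+\epsilon^2)\big(\lambda^{1/2}t^{2\mu}+\lambda t^{\mu+\beta}\big). \tag{5.14}
$$

Set $m_\lambda=\lambda^{-1/2}\sum_{|I|\le n}\|\Pi_\lambda U_I\|$. Then $\|\Pi_\lambda\Phi_I\|_X\lesssim m_\lambda$ and $|\Pi_\lambda\Phi_I|\lesssim\lambda m_\lambda$. We use the first of these for $\lambda\ge1/\tau$ and the second for $\lambda<1/\tau$. Combining (5.14) with $m_\lambda\lesssim\epsilon\lambda^{-1/2}t^\mu$ gives

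$$
\sum_\lambda\min(1,\lambda\tau)\,m_\lambda\lesssim\epsilon_*\big(t^{2\mu}\log2\tau+t^{\mu+\beta/2}\big). \tag{5.15}
$$

Summing over dyadic ranges of $\tau$ proves the improved $X$ bound. The Sobolev inequality on spheres gives the pointwise bound outside the interior, for $|I|\le n-2$.

For the interior, let $f_s=e^{ist|\xi|}P_s\hat U_I$, where the hat denotes the Fourier transform. Equation (5.2) implies

$$
\xi\cdot\partial_\xi f_s=e^{ist|\xi|}P_s\,(tF_I-SU_I-3U_I)^\wedge .
$$

Since $U_I$ is a gradient, $f_0=0$. Thus $\Pi_\lambda\Phi_I$ is a sum of integrals of $f_s$, with symbols of order $-1$ and phases $|\xi|(x\cdot\nu-st)$, where $\nu=\xi/|\xi|$ and $|x\cdot\nu-st|\gtrsim t$.

Integrate by parts once in $|\xi|$. This expresses $t\,\Pi_\lambda\Phi_I(x)$ through multipliers acting on $U_I$, $SU_I$ and $tF_I$. The multipliers have size $\lambda^{-2}$ and are smooth on the scale $\lambda$. Hence, for $|I|\le n-1$,

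$$
t|\Pi_\lambda\Phi_I|\lesssim m_\lambda+t\min\big(\lambda^{-1/2}\|\Pi_\lambda F_I\|,\ \lambda^{-2}\|F_I\|_\infty\big).
$$

We use this for $\lambda\ge1/t$, lower frequencies being covered by (5.15). The first alternative in the minimum gives $|\Phi_I|\lesssim\epsilon\tau^{-1+}$ for $|I|\le n-2$, and so $\|F_I\|_\infty\lesssim\epsilon^2t^{-2+}$ for $|I|\le n-4$. Now use the second alternative for $\lambda\ge t^{-1/4}$, and (5.14) for smaller $\lambda$. The terms containing $F_I$ sum to $O(\epsilon^2t^{2\mu}\log2t)$, which completes the proof.

With $n=40$, $\mu=\delta_{40}$ and $\beta=\eta$, the new exponent is $8\delta_{40}<\eta$. This recovers (5.5) with $C\epsilon_*$ in place of $\epsilon$.

### D. Propagation along the cones

The small powers lost so far must be removed at low order. Fix an active speed $s$ and work in $|q|\le4t^{1/8}$. Define

$$
v=rP_s(\omega)U,\qquad w(t,\omega)=\ell_s\big(\omega;\Phi(t,st\omega)\big).
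$$

Apply $rP_s$ to (3.2), and split $U=P_sU+U^\perp$.

By (3.4), the linear terms in $P_sU$ give $(\partial_t+s\partial_r)v$. Those in $U^\perp$ contain only angular derivatives, and are $O(\epsilon t^{-3/2+})$ by (5.9). The term $Q$ is equally small, by (4.1) and (5.9). By (3.5), the quasilinear term is $\ell_s(\omega;\Phi)\partial_rv$ up to an error of the same size. Finally, (5.10) lets us replace $\ell_s(\omega;\Phi)$ by $w$, at the cost of an extra factor $t^{1/8}$ in the error. Thus

$$
\big(\partial_t+(s+w)\partial_r\big)v=O(\epsilon t^{-11/8+}). \tag{5.16}
$$

The same bound holds for derivatives of the right side under words of order at most 30. This is because $S$ and $\Omega$ commute with $P_s(\omega)$, while a translation acting on $\omega$ gains a factor $1/r$.

Introduce the displacement $\zeta(t,\omega)=\int_{t_0}^tw\,dt'$ and the coordinate $p=q-\zeta$. In the coordinates $(t,p,\omega)$, the operator in (5.16) is $\partial_t$. Let $\mathcal D$ denote any of $\partial_t$, $\partial_p$, $\Omega$ and $t\partial_t+p\partial_p$ in these coordinates. The families $\mathcal D$ and $Z$ are linear combinations of each other. Apart from harmless bounded factors, the coefficients are $w$, $\Omega\zeta$ and $tw-\zeta$. These and their derivatives are $O(\epsilon t^+)$ by (5.5).

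It follows that $|\partial_t\mathcal D^mv|\lesssim\epsilon t^{-11/8+}$ for $m\le30$ and $|p|\le2t^{1/8}$. A line of constant $p$ enters this region at a time of order $\langle p\rangle^8$, and (5.6) then gives $|\mathcal D^mv|\lesssim\epsilon\langle p\rangle^{-3/4+}$. Integrating from that time, we find

$$
|\mathcal D^mv|\lesssim\epsilon\langle p\rangle^{-2/3},\qquad m\le30, \tag{5.17}
$$

with no growth in time.

#### Size of the displacement

To return from $\mathcal D$ to $Z$ we need a better bound on $w$. It comes from the fact that the flux in a wave is unaffected by a radial displacement.

Let $Y^{(2)}$ be the quadratic form $Y$ at $\Phi=0$. Let $\chi$ be a smooth cutoff, equal to 1 on $[-\frac32,\frac32]$ and supported in $(-2,2)$. Write

$$
Y=\sum_{s\ \rm active}y_s+Y',\qquad y_s=\chi(p/t^{1/8})\,r^{-2}\,Y^{(2)}(v,v).
$$

By (5.9) and (5.11), $\|Z^JY'\|_{X'}\lesssim\epsilon^2t^{-1-1/16+}$ for $|J|\le30$.

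The flux $\int y_sr^2dr=\int\chi Y^{(2)}(v,v)\,dp$ is $O(\epsilon^2)$ by (5.17). So are its derivatives under $\Omega$, $\partial_t$ and $t\partial_t$, the last because $t\partial_t\int f\,dp=\int(t\partial_t+p\partial_p+1)f\,dp$. Consequently

$$
\Big|\int(Z^Jy_s)\,r^2dr\Big|\lesssim\epsilon^2
$$

whenever $J$ contains no spatial translation. For every $J$ of order at most 30, the integral of the absolute value is $O(\epsilon^2t^+)$.

Pair $Z^Jy_s$ with a function $g$ of frequency $\lambda\le1$ and unit $L^2$ norm. If $J$ contains no spatial translation, replace $g(r\omega)$ by $g(st\omega)$. By (5.3), the main term is $O(\epsilon^2t^{-1}\lambda^{1/2})$ and the error is $O(\epsilon^2t^{-7/8+}\lambda^{3/2})$. If $J$ contains a spatial translation, move it onto $g$; the result is bounded by the same error.

Now $Y_I$ is a linear combination of the $Z^JY$ with $|J|\le|I|$. Using (5.13) for $G_I$, and then Duhamel's formula, we obtain for $|I|\le30$ and $\lambda\le1$

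$$
\|\Pi_\lambda U_I\|\lesssim\epsilon\lambda^{1/2}\big(\log2t+\lambda^{1/2}t^{1/8+}\big).
$$

Sum over $\lambda\le t^{-1/3}$ as in (5.15), and apply the Sobolev inequality on the sphere $r=st$. For $|I|\le28$, the part of $\Phi_I$ at these frequencies is $O(\epsilon t^{-1}\log^22t)$ on the cone.

The remaining part is an average of $\Phi_I(x)-\Phi_I(x-z)$ against a rapidly decreasing kernel of width $t^{1/3}$. Fix $\omega=x/|x|$. By (5.5) and (5.10), the gradient of $\ell_s(\omega;\Phi_I)$ is $O(\epsilon t^{-3/2+})$ within a distance $t^{1/2}$ of $x$. This part therefore contributes only $O(\epsilon t^{-7/6+})$ to $\ell_s(\omega;\Phi_I)$.

Since $S$ and $\Omega$ are tangent to the cone, we conclude that up to 28 weighted derivatives of $w$ are $O(\epsilon t^{-1}\log^22t)$. Those of $\zeta$ are $O(\epsilon\log^32t)$.

We can now convert (5.17) back to the vector fields $Z$, losing only powers of $\log t$. Nothing is lost for translations, whose coefficients involve $\zeta$ only through $w$ and $r^{-1}\Omega\zeta$. Together with (5.9) and (5.11), this gives for $|I|\le28$

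$$
\|U_I\|+t\|U_I\|_\infty+t\|U_I\|_{\rm ray}\lesssim
\begin{cases}\epsilon,& j(I)=0,\\ \epsilon(\log2t)^C,& j(I)>0.\end{cases} \tag{5.18}
$$

The estimate of section V C now applies with $n=28$ and $\mu=\delta/14$. Iterating it finitely many times from $\beta=\eta$ brings $\beta$ below $7\mu$, so

$$
|\Phi_I|\lesssim\epsilon\,\tau^{-1+\delta/2},\qquad|I|\le24. \tag{5.19}
$$

Finally, we can sharpen (5.13) at all orders. In a product $U_JU_L$ occurring in $Y_I$, one factor has order at most 20. If that factor has weight zero, it obeys (5.18) without logarithms. Otherwise the other factor has weight at most $j(I)-1$, and the logarithms are absorbed by $t^\delta$. Hence $\|Y_I\|_{X'}\lesssim\epsilon^2t^{-1+\delta_{j(I)}}$, and

$$
\|\Pi_\lambda U_I\|+t\|\Pi_\lambda F_I\|\lesssim\epsilon\big(\lambda^{1/2}t^{\delta_{j(I)}}+\lambda t^+\big),\qquad|I|\le40. \tag{5.20}
$$

## VI. ENERGY ESTIMATES

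### A. Polarization on average

At top order (5.9) is not available, since its proof uses additional vector fields. It has a substitute, which holds on average in time because a ray can stay near a cone only by moving along it. The idea is that of the phase space propagation estimates of scattering theory [18].

Let $s$ be active, and write $D=-i\nabla$. Let $a(\omega,\xi)$ be a smooth matrix, homogeneous of degree zero in $\xi$, such that

$$
a(\omega,\xi)P_{s'}(\xi)=0\quad\text{whenever}\quad s'\xi/|\xi|=s\omega. \tag{6.1}
$$

*There are constants $\kappa\in(0,\frac1{16})$ and $c>0$ such that, if $\partial_tV+A^i\partial_iV=F$, $T^{-1}\le\lambda\le T$ and $h=(\lambda T)^{-1}$, then*

$$
\Big(\frac1T\int_T^{2T}\!\!\int_{|q|\le cTh^{4\kappa}}|a(\omega,D)\Pi_\lambda V|^2\,d^3x\,dt\Big)^{1/2}
\lesssim h^\kappa\Big(\|\Pi_\lambda V(T)\|+\int_T^{2T}\|\Pi_\lambda F\|\,dt\Big). \tag{6.2}
$$

The time integrals may be stopped at $T_*$. For $T\ge t_0$, the region of integration contains the strip.

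By Duhamel's formula and Minkowski's inequality, it suffices to consider $V=e^{-is't|D|}P_{s'}(D)V_0$. Rescale $t$ and $x$ by $T$, so that the frequency becomes $1/h$. Put $b=ch^{4\kappa}$, and let $\varsigma_t(x,\xi)$ be the symbol $\chi(q/b)\,aP_{s'}$, cut off to $|\xi|\sim1$. For small $c$ it is supported away from $x=0$, and each derivative costs at most a factor $b^{-1}$. The square of the left side of (6.2) is bounded by the expectation value of

$$
\mathcal A=\int_1^2e^{is't|D|}\,\varsigma_t(x,hD)^*\varsigma_t(x,hD)\,e^{-is't|D|}\,dt .
$$

We use three standard facts about semiclassical operators with compactly supported symbols [19]. Products and adjoints correspond to those of the symbols, up to $O(h)$. Conjugation by the propagator transports the symbol along the rays, up to $O(h)$ (Egorov's theorem). The operator norm is bounded by a constant times the supremum of the symbol, up to $O(h^{1/2})$. Each error involves only finitely many derivatives of the symbols. Hence, for some fixed $m$,

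$$
\|\mathcal A\|\lesssim\sup_{x,\xi}\int_1^2|\varsigma_t(x+s't\nu,\xi)|^2dt+h^{1/2}b^{-m},\qquad\nu=\xi/|\xi| .
$$

Along a ray, $q(t)=|x+s't\nu|-st$ is convex, and (6.1) gives

$$
|aP_{s'}|^2\lesssim|s'\nu-s\omega|^2=\dot q^2+r\ddot q .
$$

The set $|q|\le2b$ consists of at most two intervals, on which $r\sim1$ and $|\dot q|+\ddot q\lesssim1$. Over this set $\int\dot q^2\lesssim\int|\dot q|\lesssim b$. The part where $|\dot q|\ge b^{1/2}$ has measure $O(b^{1/2})$, and over the rest $\int\ddot q\le2b^{1/2}$. Thus $\|\mathcal A\|\lesssim b^{1/2}+h^{1/2}b^{-m}$. This is $O(h^{2\kappa})$ for small enough $\kappa$, which proves (6.2). Note that $\kappa$ does not depend on $\delta$.

#### The change of speed at top order

Let $[\![f]\!]$ be the root mean square over $[T,2T]$ of the $X$ norm of $f$ restricted to the strip. We claim that

$$
[\![\ell_s(\omega;\Phi_J)]\!]\lesssim\epsilon\,T^{\delta_{j(J)}},\qquad|J|\le40. \tag{6.3}
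$$

It is essential that no logarithm appears here.

Frequencies above $T^{\kappa/4}$ contribute $O(\epsilon T^{-\kappa/8+})$, by (5.3) and (5.4). Frequencies below $1/T$ contribute $O(\epsilon T^{\delta_{j(J)}})$, by Bernstein's inequality and (5.20).

For the remaining frequencies set $f=\ell_s(\omega;\Pi_\lambda\Phi_J)$. Then $f=a(\omega,D)\Pi_\lambda|D|^{-1}U_J$, where $a(\omega,\xi)V=-i\ell_s(\omega;\nu^iV_i)$. This symbol satisfies (6.1), by the first equation in (4.1). The region in (6.2) has width at least $c/\lambda$, so on that region

$$
\|f\|_X^2\lesssim\|f\|\,\big(\|\partial_rf\|+\lambda\|f\|\big).
$$

Apply (6.2) to the first factor, and (5.20) to both. This gives

$$
[\![f]\!]\lesssim\epsilon\,(\lambda T)^{-\kappa/2}\big(T^{\delta_{j(J)}}+\lambda^{1/2}T^+\big).
$$

The sum over $T^{-1}\le\lambda\le T^{\kappa/4}$ is $O(\epsilon T^{\delta_{j(J)}}+\epsilon T^{-3\kappa/8+})$, which proves (6.3).

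### B. Growth of the energy

Let $\Sigma(\Phi,\xi)$ be the sum of $P^TP$ over the eigenprojections of $A^i(\Phi)\xi_i$. It is smooth and positive, and $\Sigma A^i(\Phi)\xi_i$ is symmetric. The operator $\Sigma(\Phi,D)$ differs from $\Sigma(0,D)$ by $O(\|\Phi\|_\infty)$ in norm. The energy $e_I=\langle\Sigma(\Phi,D)U_I,U_I\rangle$ is therefore comparable to $\|U_I\|^2$.

Expanding $\Sigma$ in spherical harmonics in $\xi$ and using Calderón's commutator estimate [20] gives the usual energy inequality [17],

$$
\frac{de_I}{dt}\le C\|\partial\Phi\|_\infty\|U_I\|^2+C\|\Phi\|_\infty\|U_I\|\,\|N_I\|+2\langle W,N_I\rangle,\qquad W=\Sigma(0,D)U_I . \tag{6.4}
$$

Let $|I|\le40$ and $j=j(I)$. We show that each term on the right contributes $O(\epsilon^3T^{2\delta_j})$ over an interval $[T,2T]$.

For the first term this follows from (5.18). The product estimates of section V C give $\|N_I\|\lesssim\epsilon^2t^{-1+}$, and they bound the cubic part of $N_I$ by $\epsilon^3t^{-2+}$. This disposes of the second term and of the cubic terms. The quadratic terms of (5.1) are of three kinds.

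(i) *Products of two $U$'s.* These include $B^i(\Phi_J)\partial_iU_L$ when $J$ contains a translation. One factor has order at most 20. Counting weights as in the derivation of (5.20), the product is $O(\epsilon^2t^{-1+\delta_j})$ in $L^2$.

(ii) *Terms $B^i(\Phi_J)\partial_iU_L$ with $J$ purely weighted and $1\le|J|\le20$.* Here $\partial_iU_L$ has weight at most $j-1$. By (5.19) the product is again $O(\epsilon^2t^{-1+\delta_j})$ in $L^2$.

(iii) *Terms $\mathcal N=B^i(\Phi_J)\partial_iU_L$ with $J$ purely weighted and $|J|>20$.* Now $|L|\le19$, and $\|\mathcal N\|+\|\nabla\mathcal N\|\lesssim\epsilon^2t^{-1+}$. The rest of this subsection treats these terms. We call a contribution to $\langle W,\mathcal N\rangle$ negligible if its integral over $[T,2T]$ is $\epsilon^3$ times a negative power of $T$.

The frequencies of $W$ above $T^{\kappa/4}$ are negligible, by the bound on $\nabla\mathcal N$. Those below $T^{-1/2}$ are negligible by (5.20). Let $W'$ be the remaining part of $W$. The region outside the strips is negligible by (5.5) and (5.11).

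In the strip of speed $s$, (5.9) allows us to replace $\partial_iU_L$ by $\omega_iP_s\partial_rU_L$, with negligible error. By (3.5), what remains is the integral over the strip of

$$
(1-P_s^T)W'\cdot B^i(\Phi_J)\omega_iP_s\partial_rU_L
\;+\;\ell_s(\omega;\Phi_J)\,W'\cdot P_s\partial_rU_L , \tag{6.5}
$$

where $P_s=P_s(\omega)$.

The symbol $(1-P_s(\omega)^T)\Sigma(0,\xi)$ satisfies (6.1). Indeed $\Sigma(0,\xi)P_{s'}(\xi)=P_{s'}(\xi)^TP_{s'}(\xi)$, and $P_{s'}(\xi)=P_s(\omega)$ when $s'\nu=s\omega$. For the frequencies in $W'$ we have $h\le T^{-1/2}$, and the bracket on the right of (6.2) is $O(\epsilon T^{\kappa/4+})$ by (5.20). The $L^2$ norm of $(1-P_s^T)W'$ on the strip thus has root mean square $O(\epsilon T^{-\kappa/4+})$. The first term of (6.5) is therefore negligible.

The time integral of the second term is at most a constant times

$$
T\,\sup_t\|W'\|\;[\![\ell_s(\omega;\Phi_J)]\!]\;\sup_t\|\nabla U_L\|_{\rm ray}.
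$$

If $j(L)=0$, this is $O(\epsilon^3T^{2\delta_j})$ by (5.18) and (6.3). If $j(L)>0$, then $j(J)\le j-1$, and the logarithms in (5.18) are absorbed by $T^\delta$. This completes the treatment of (iii).

Summing over dyadic intervals, we obtain

$$
\|U_I\|^2\lesssim\epsilon_0^2+\epsilon^3t^{2\delta_j}\lesssim\epsilon_*^2\,t^{2\delta_j}. \tag{6.6}
$$

### C. Global existence and completeness

Both (5.4) and (5.5) have now been recovered with $C\epsilon_*=C\epsilon(\Lambda^{-1}+\epsilon)^{1/2}$ in place of $\epsilon$. Fix $\delta$ small enough for the estimates above, and so that $\eta\le\theta$. Then choose $\Lambda$ large, and finally $\epsilon_1$ small, so that $C\epsilon_*\le\epsilon/2$. By continuity the bounds hold as long as the solution exists, and the solution therefore exists for all $t\ge1$. The same argument applies to the past. The decay rates in the theorem are (5.5) and (5.18).

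Along a future directed causal geodesic with affine parameter $\sigma$, the spatial velocity is bounded by a multiple of $dt/d\sigma$. The connection coefficients are $O(\epsilon_0/t)$, so

$$
\Big|\frac{d}{dt}\log\frac{dt}{d\sigma}\Big|\le\frac{C\epsilon_0}{t}.
$$

Hence $dt/d\sigma\lesssim t^{C\epsilon_0}$, and $\sigma$ is unbounded once $C\epsilon_0<1$. Likewise $u^a$ is a smooth vector field on $\mathbb R^4$ that is uniformly close to $\partial_t$. Its flow lines are complete and never meet. This proves the theorem.

## VII. DISCUSSION

The question raised in Ref. [1] has an affirmative answer near flat spacetime. When the symmetrized derivative term completes the kinetic term to $\nabla_au_b\nabla^au^b$, with $0<c_1<1$, no gradient singularity forms from small asymptotically flat data, with gravitational backreaction fully included. The same is true throughout the family of section II A.

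Two effects are responsible. The new term gives the helicity zero mode a nonzero speed, so that it disperses. The relation (2.3) then prevents that mode from steepening. This relation is not visible in the linear spectrum, and it involves the metric in an essential way: according to (4.4), it expresses a cancellation between the lapse and the longitudinal stretching carried by the wave.

The proof uses (2.3) only through (4.4). If the relation fails, the self-interaction (4.2), (4.3) is that of the Hunter-Saxton equation [21], whose solutions develop infinite gradients. One should then expect singularities at exponentially late times, although we have not proved this converse. We have also excluded coincident wave speeds, for which different helicities can resonate. Matter couplings and large data lie outside the scope of the theorem.
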